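# Strong Converse Exponent and Dispersion of Low-Noise Pauli Channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the highest fidelity with which entanglement can be sent through $n$ uses of a qubit Pauli channel, allowing arbitrary encoders and decoders. For all channels whose noise is below an absolute constant, we show that the strong converse holds at the hashing rate, and we determine its exact exponent at every rate between the hashing rate and one qubit per channel use. We also determine the channel dispersion, and the reliability function above the critical rate. Random stabilizer codes attain all three. For the depolarizing channel, a second argument applies at every noise level up to one percent. It gives the dispersion, and both exponents on explicit intervals of rates.

*Keywords:* Pauli channels, depolarizing channel, quantum capacity, strong converse exponent, dispersion, reliability function, reverse hypercontractivity.

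## 1 Introduction

Quantum memories and links protect information with a limited number of physical qubits, each of which is only slightly noisy. Capacity alone says little about such systems. One also needs to know how much rate is lost at a given blocklength, how fast the error vanishes below capacity, and how fast the fidelity collapses above it. The standard model for these questions is the Pauli channel, which applies a Pauli error drawn from a distribution $p$ to each qubit. Let $q$ denote the probability of a nontrivial error.

Bennett *et al.* [1] showed that the hashing rate
$$C=1-H(p)\quad\text{qubits per channel use}\tag{1}$$
is achievable. Converses are difficult because a quantum code need not identify the error in order to correct it. DiVincenzo, Shor and Smolin [2] used such degenerate codes to exceed (1) on very noisy depolarizing channels. At low noise, Leditzky, Leung and Smith [3] proved that the depolarizing capacity is $C+O(q^2\log(1/q))$. The recent preprint [4] leaves open whether it equals $C$ for any $q\in(0,1/4)$, and shows that this is equivalent to a conjectured inequality for errors of a single weight.

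The finer questions have been answered for special channels. Tomamichel, Wilde and Winter [5] proved that the Rains information is a strong converse rate. This bound is tight for dephasing, but at low depolarizing noise it exceeds $C$ by $q\log3$. Tomamichel, Berta and Renes [6] found the dispersion of the dephasing channel, while their bounds for the depolarizing channel differ already in the first-order term. Hamada [7] obtained achievable error exponents for Pauli channels. Cheng [8] gives sharp asymptotics for the erasure channel. Note that a strong converse at the regularized capacity would not by itself identify an exponent or a dispersion.

In this paper, we prove non-asymptotic converses which match the performance of random stabilizer codes at low noise, and thereby determine these quantities. The main step constructs a test operator on the channel output from a function on a classical product space. Reverse hypercontractivity was used for strong converses by Liu, van Handel and Verdú [9]. Beigi, Datta and Rouzé [10] extended that method to classical-quantum problems. Here the channel inputs may be arbitrarily entangled.

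Section 2 describes the model. Section 3 treats all Pauli channels with sufficiently low noise. Section 4 gives explicit results for the depolarizing channel, and Section 5 concludes. The operator inequalities are proved in the appendices.

## 2 Channel Model

Index the Pauli matrices $\sigma_e$ by $e\in\mathcal G=\mathbb F_2^2$, with $\sigma_0=I$. The channel is
$$\rho\mapsto\sum_{e\in\mathcal G}p(e)\,\sigma_e\rho\,\sigma_e ,\qquad q=1-p(0)\in(0,1/2).$$
It is *depolarizing* if $p(e)=q/3$ for $e\neq0$. For $e\in\mathcal G^n$ we write $\sigma_e=\bigotimes_i\sigma_{e_i}$ and $p(e)=\prod_ip(e_i)$, and similarly for other functions on $\mathcal G$. The weight $|e|$ is the number of nonzero coordinates. We write $\log$ for the base-two logarithm.

An $(n,M)$ code consists of a state shared by an $M$-dimensional reference $K$ and $n$ input qubits, together with a decoding channel from the $n$ output qubits to an $M$-dimensional system $K'$. Let $F_e\in[0,1]$ be the overlap of the decoded state with the maximally entangled state $\Phi_{KK'}$ when the error is $e$. We set
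$$F=\sum_ep(e)F_e,\qquad \mu=\frac{2^n}{M}.$$
This model includes entanglement transmission. Forward classical communication only produces mixtures of such codes, so the converses cover it too.

Let $F^*(n,R)$ be the largest fidelity with $M=2^{\lceil nR\rceil}$. Let $M^*(n,\epsilon)$ be the largest $M$ for which $F\ge1-\epsilon$ is possible.

We denote the Rényi entropy by $H_\alpha$, so that $\log\|p\|_\alpha=-(1-1/\alpha)H_\alpha(p)$. Let $p^{[\alpha]}$ be the distribution proportional to $p^\alpha$. Its entropy is continuous and strictly decreasing in $\alpha$, and tends to zero as $\alpha\to\infty$. For every distribution $P\ll p$ on $\mathcal G$,
$$\mathrm{KL}(P\|p)=\frac1\alpha\,\mathrm{KL}(P\|p^{[\alpha]})+\Big(1-\frac1\alpha\Big)\big(H_\alpha(p)-H(P)\big).\tag{2}$$

The benchmark is the usual random stabilizer bound (see, e.g., [7]). List the errors in order of decreasing probability, and let $\mathrm{rk}(e)$ be the position of $e$. For a uniformly random stabilizer code with $M=2^k$, two distinct errors share a syndrome with probability at most $2^{k-n}$. Correcting the first listed error with the observed syndrome shows that some code has
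$$1-F\le\sum_ep(e)\min\{1,\ (\mathrm{rk}(e)-1)2^{k-n}\}.\tag{3}$$

## 3 Pauli Channels with Low Noise

### 3.1 Upper Bounds on the Fidelity

We begin with a bound of even Rényi order. The smallness condition in it does not depend on the order or on the blocklength.

**Proposition 1.** *Let $\delta=10^{-13}$, and let $\beta\ge2$ be an even integer. Suppose that $D:\mathcal G\to[0,\infty)$ satisfies $D(e)\le\delta D(0)$ for $e\ne0$. Then every $(n,M)$ code satisfies*
$$\sum_{e\in\mathcal G^n}D(e)F_e\le\mu^{1-1/\beta}\,\|D\|_\beta^n.\tag{4}$$

**Proof:** Given in Appendix B.

Since each $F_e$ lies in $[0,1]$, a truncation extends this bound to all orders.

**Proposition 2.** *If $q/(1-q)\le\delta^2$, then every code satisfies, for all $\alpha>1$ and $\lambda>0$,*
$$F\le2\,\mu^{1-1/\alpha}\|p\|_\alpha^n,\tag{5}$$
$$F\le\Pr\{p(e)\ge\lambda\}+(\mu\lambda)^{1/2}.\tag{6}$$

**Proof:** Let $\alpha\ge1$, and let $\beta$ be the least even integer with $\beta\ge\alpha$. Then $1/2\le\alpha/\beta\le1$, so Proposition 1 applies to $D=p^{\alpha/\beta}$. Put $N=\|p\|_\alpha^{n\alpha}$. Separating the errors with $p(e)\ge\lambda$ from the others gives
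$$F\le\Pr\{p(e)\ge\lambda\}+\lambda^{1-\alpha/\beta}\mu^{1-1/\beta}N^{1/\beta}.$$
The case $\alpha=1$ is (6). For $\alpha>1$, the first term is at most $\lambda^{1-\alpha}N$. With $\lambda^\alpha=N/\mu$, this bound and the second term both equal $\mu^{1-1/\alpha}N^{1/\alpha}$. $\square$

### 3.2 Exponents and Dispersion

Let $V$ be the variance of $\log p(e)$ for a single channel use, and let $R_{\rm cr}=1-H(p^{[1/2]})$. Let $Q$ be the standard Gaussian tail function. The following is our main result.

**Proposition 3.** *There is an absolute constant $q_0>0$ such that every Pauli channel with $0<q\le q_0$ has the following properties.*

*(a) For $C<R<1$,*
$$\lim_{n\to\infty}-\frac1n\log F^*(n,R)=\sup_{\alpha>1}\Big(1-\frac1\alpha\Big)\big(R-1+H_\alpha(p)\big)>0.\tag{7}$$

*(b) For $0<\epsilon<1$,*
$$\log M^*(n,\epsilon)=nC-\sqrt{nV}\,Q^{-1}(\epsilon)+O(\log n).\tag{8}$$

*(c) For $R_{\rm cr}<R<C$,*
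$$\lim_{n\to\infty}-\frac1n\log\big(1-F^*(n,R)\big)=\max_{0\le\rho\le1}\rho\big(1-R-H_{1/(1+\rho)}(p)\big).\tag{9}$$

**Proof:** Choose $q_0$ so that $3\sqrt{q_0/(1-q_0)}\le\delta^2$. Proposition 2 then applies to $p^{[a]}$ for all $a\in[1/2,1]$.

(a) Let $\alpha>1$ solve $H(p^{[\alpha]})=1-R$. By (2), the supremum in (7) is attained at $\alpha$ and equals $\mathrm{KL}(p^{[\alpha]}\|p)>0$. The converse is therefore (5) at this $\alpha$.

For achievability, fix $\alpha_1>\alpha$ and put $k=\lceil nR\rceil$. Take type classes $\mathcal T_n$ in the support of the error distribution whose types tend to $p^{[\alpha_1]}$. For large $n$ we have $|\mathcal T_n|\le2^{n-k-1}$. The first $|\mathcal T_n|$ listed errors have total probability at least $p(\mathcal T_n)$, so (3) gives
$$F\ge\tfrac12\,p(\mathcal T_n)=2^{-n\,\mathrm{KL}(p^{[\alpha_1]}\|p)-o(n)}.$$
Now let $\alpha_1\downarrow\alpha$.

(b) Take $\mu\lambda=n^{-2}$ in (6). Then
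$$1-\epsilon\le\Pr\{-\log p(e)\le n-\log M+2\log n\}+O(n^{-1/2}).$$
In the other direction, (3) and $\mathrm{rk}(e)\le1/p(e)$ give a code with
$$1-F\le\Pr\{-\log p(e)>n-k-\tfrac12\log n\}+n^{-1/2}.$$
Since $V>0$, the Berry–Esseen theorem applied to these two bounds proves (8).

(c) Insert $\min\{1,x\}\le x^\rho$ and $\mathrm{rk}(e)\le\sum_{e'}(p(e')/p(e))^{1/(1+\rho)}$ into (3). This achieves the right side of (9).

For the converse we use the standard change of measure. Let $a\in(1/2,1)$ solve $H(p^{[a]})=1-R$, and put $P=p^{[a_1]}$ with $1/2<a_1<a$. Since $R>1-H(P)$, (6) and the law of large numbers show that the fidelity $F_P$ of any sequence of rate-$R$ codes on the channel $P$ tends to zero. Data processing for the map from $e$ to a bit with mean $F_e$ gives
$$n\,\mathrm{KL}(P\|p)\ge(1-F_P)\log\frac1{1-F}-1 .$$
Letting $n\to\infty$ and then $a_1\uparrow a$ bounds the exponent by $\mathrm{KL}(p^{[a]}\|p)$. By (2), this is the expression maximized in (9), evaluated at $\rho=1/a-1$. $\square$

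**Remark 1.** Some restriction on the noise is necessary, by [2]. The value supplied by this proof, $q_0=10^{-54}$, is extremely small. The next section reaches realistic noise levels over a narrower range of rates.

## 4 Depolarizing Channel with Noise up to One Percent

### 4.1 Upper Bounds on the Fidelity

For the depolarizing channel, all errors of weight $j$ have the same probability $\lambda_j=(1-q)^{n-j}(q/3)^j$. As in [4], it is useful to consider one weight at a time.

**Proposition 4.** *For the depolarizing channel with $0<q\le1/100$, every code satisfies*
$$\sum_{|e|=j}p(e)F_e\le(\mu\lambda_j)^{1/4},\qquad 0\le j\le n.\tag{10}$$

**Proof:** Given in Appendix C.

### 4.2 Exponents and Dispersion

Let $C_0\approx0.903$ be the hashing rate of the depolarizing channel with $q=1/100$.

**Proposition 5.** *For the depolarizing channel with $0<q\le1/100$:*

- *the expansion (8) holds for all $0<\epsilon<1$;*
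- *the identity (7) holds for $C<R\le1-H(p^{[4/3]})$;*
- *the identity (9) holds for $\max\{R_{\rm cr},C_0\}<R<C$.*

*Moreover, the fidelity vanishes exponentially at every rate above $C$.*

**Proof:** Since $\lambda_{j+1}/\lambda_j\le1/297$, summing (10) over the weights with $\lambda_j<\lambda$ gives
$$F\le\Pr\{p(e)\ge\lambda\}+2(\mu\lambda)^{1/4}.\tag{11}$$
This proves the last assertion, by the Chernoff bound. It also replaces (6) in the proofs of Proposition 3(b) and (c). In (c), the condition $R>C_0$ allows $P$ to be chosen with noise below $1/100$.

Next let $1<\alpha\le4/3$ and $\theta=1-1/\alpha\le1/4$. The channel $P=p^{[\alpha]}$ is depolarizing and has less noise than $p$. Let $P_j$ be the probability it assigns to one error of weight $j$. Then (10) gives
$$\sum_{|e|=j}P(e)F_e\le\min\{1,(\mu P_j)^{1/4}\}\le(\mu P_j)^\theta .$$
Multiply by $\lambda_j/P_j$, use $\lambda_jP_j^{\theta-1}=\|p\|_\alpha^n$, and sum over $j$. We obtain
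$$F\le(n+1)\,\mu^{1-1/\alpha}\|p\|_\alpha^n,$$
which replaces (5) in the proof of Proposition 3(a). $\square$

**Remark 2.** At $q=1/100$, the strong converse exponent is determined from $C\approx0.903$ up to $R\approx0.981$.

**Remark 3.** The first-order term of (8) shows that the quantum capacity is $C$ for $q\le1/100$. By Theorem IX.2 of [4], this also proves Conjecture IX.1 of that paper.

## 5 Conclusion

We have determined the strong converse exponent, the dispersion and the high-rate reliability function of Pauli channels with low noise. In each case, no code improves on random stabilizer codes decoded by the most likely error. For depolarizing noise up to one percent, we have obtained the dispersion, and both exponents on explicit intervals. We have not found the coefficient of $\log n$ in (8), the reliability function below the critical rate, or the largest noise level at which (7)–(9) remain valid.

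## Appendix A: Preliminaries

Let $\tau$ be the normalized trace on the qubits, and let $\beta'=\beta/(\beta-1)$. Expectations over $\mathcal G^n$ are uniform unless another law is named. The first lemma is a form of the usual duality argument for sandwiched Rényi entropies [11].

**Lemma 1.** *Let $w\ge0$ be a function on $\mathcal G^n$, let $\beta>1$, and put $W=\sum_e\sqrt{w(e)}\,|e\rangle\otimes\sigma_e$. For every code with $\sum_ew(e)F_e>0$ there is $Z\ge0$, supported on $\mathrm{span}\{|e\rangle:w(e)>0\}$ and with $\operatorname{tr}Z^{\beta'}=1$, such that for all $Y>0$,*
$$\sum_ew(e)F_e\le\big[\mu\,\tau(Y^{-\beta'})\big]^{1/\beta'}\,\big\|W^\dagger(Z\otimes Y)W\big\|.\tag{12}$$

**Proof:** By linearity we may take the input to be a unit vector $\psi$. Let $U$ be an isometric dilation of the decoder, with outputs $K'$ and $J$. The left side of (12) equals $|\langle\Phi\otimes\Xi|UW\psi\rangle|^2$, where $\Xi$ is the normalization of $\langle\Phi|UW\psi\rangle$. Let $\zeta$ and $\zeta_J$ be the marginals of $\Xi$ on the error register and on $J$, and put $Z=\zeta^{1/\beta'}$.

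With inverses taken on supports, Cauchy–Schwarz bounds the left side by
$$\langle\psi|W^\dagger(Z\otimes Y)W|\psi\rangle\cdot\langle\Phi\otimes\Xi|Z^{-1}\otimes UY^{-1}U^\dagger|\Phi\otimes\Xi\rangle .$$
By the Schmidt decomposition of $\Xi$, the second factor equals $M^{-1}\operatorname{tr}[(I_{K'}\otimes\zeta_J^{1/\beta})UY^{-1}U^\dagger]$. By Hölder's inequality, this is at most $M^{-1/\beta'}\|Y^{-1}\|_{\beta'}$. $\square$

Define the characters $\chi_a$ of $\mathcal G$ by $\sigma_x\sigma_a\sigma_x=\chi_a(x)\sigma_a$. For a function $y$ on $\mathcal G^n$, put
$$\kappa_x(t)=I+t\sum_{a\ne0}\chi_a(x)\sigma_a,\qquad \Lambda_t(y)=\mathbb E_x\Big[y(x)\bigotimes_i\kappa_{x_i}(t)\Big].$$
Then $\Lambda_t(\chi_a)=t^{|a|}\sigma_a$. For $0\le t\le1/\sqrt3$ we have $\kappa_x(t)\ge0$, so $\Lambda_t$ is unital and completely positive. Jensen's inequality, applied in an eigenbasis of $\Lambda_t(y)$, then gives
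$$\tau\big(\Lambda_t(y)^{-2}\big)\le\mathbb E\,y^{-2}\qquad(y>0).\tag{13}$$

## Appendix B: Proof of Proposition 1

Normalize $D(0)=1$, regard $D$ also as a diagonal $4\times4$ matrix, and write $\beta=2m$. We need two lemmas. The first is the reverse hypercontractive inequality of Mossel, Oleszkiewicz and Sen [12].

**Lemma 2.** *Let $\nu$ be a distribution on a finite set, and let $T=\eta I+(1-\eta)\mathbb E_\nu$. If $s<r<1$ and $0\le\eta\le(1-r)/(1-s)$, then $\|T^{\otimes n}g\|_s\ge\|g\|_r$ for all $g>0$, with norms taken under $\nu^{\otimes n}$.*

The second is proved by an even-moment expansion in the manner of Bonami [13].

**Lemma 3.** *Let $\Delta(\omega)$ be Hermitian $4\times4$ matrices indexed by a probability space with 16 points. Assume that $\mathbb E\Delta=0$ and that $\operatorname{tr}(D^{\beta-1}\Delta(\omega))=0$ for all $\omega$. Assume also that, with $\varepsilon=1/400$, all entries have modulus at most $\varepsilon$ and $|\Delta_{00}|\le\varepsilon/m$. Then, for Hermitian $Z$ and independent $\omega_1,\dots,\omega_n$,*
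$$\Big\|\operatorname{tr}\Big[Z\bigotimes_i(D+\Delta(\omega_i))\Big]\Big\|_{L^2}\le\|Z\|_{\beta'}\|D\|_\beta^n .$$

**Proof:** Let $B$ be the $4\times4$ matrix with $B_{00}=1/m$ and all other entries equal to $1$. Write $\operatorname{tr}(D+uB)^\beta=\sum_kc_ku^k$, so that $c_k\ge0$. We first show that
$$\sum_{k\ge2}c_ku^k\le(1+10^4u^2)^m-1\qquad(u\ge0).\tag{14}$$

The norm of $D+uB$ is at most that of
$$\begin{pmatrix}1+u/m&\sqrt3\,u\\ \sqrt3\,u&1/4+3u\end{pmatrix},$$
which is at most $(1+1/m)(1+6u^2)$ when $u\le1/12$. For $u\ge1/12$ we use instead $\|D+uB\|^2\le(1+4u)^2\le1+112u^2$. With $v=112u^2$, both cases give
$$\operatorname{tr}(D+uB)^\beta\le30(1+v)^m .$$

If $v\le1/m$, comparison with the point $v=1/m$ bounds the left side of (14) by $82\,mv\le10^4mu^2$. If $v\ge1/m$, Bernoulli's inequality gives
$$\Big(\frac{1+10^4u^2}{1+v}\Big)^m\ge\Big(1+\frac{88}{m+1}\Big)^m\ge45 .$$
In either case (14) follows.

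By duality, it suffices to show that $X=\mathbb E[g\bigotimes_i(D+\Delta(\omega_i))]$ satisfies $\|X\|_\beta\le\|D\|_\beta^n\|g\|_{L^2}$ for every real $g$. We use induction on $n$. Expand $g=\sum_{j=0}^{15}\phi_j(\omega_n)g_j$ in a real orthonormal basis with $\phi_0=1$. Then
$$X=X_0\otimes D+\sum_{j\ge1}X_j\otimes\Delta_j,\qquad\Delta_j=\mathbb E[\phi_j\Delta],$$
where $X_j$ is built from $g_j$ on $n-1$ coordinates. Moreover $|\Delta_j|\le\varepsilon B$ entrywise. Put $x_j=\|X_j\|_\beta$ and $x^2=\sum_{j\ge1}x_j^2$.

Expand $\operatorname{tr}X^\beta$ into words. Those containing exactly one factor $\Delta_j$ have trace zero. For those containing at least two, apply Hölder's inequality to the factors $X_j$ and the entrywise bound to the factors $\Delta_j$. Since $10^4(\varepsilon\sum_{j\ge1}x_j)^2\le x^2$, the homogeneous form of (14) gives
$$\|X\|_\beta^\beta\le x_0^\beta\|D\|_\beta^\beta+(x_0^2+x^2)^m-x_0^\beta\le\|D\|_\beta^\beta\,(x_0^2+x^2)^m .$$
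The induction hypothesis for the $X_j$ completes the proof. $\square$

We now apply Lemma 1 with $w=D$, and construct $Y$ for the resulting $Z$.

**Step 1: A classical representation.** Take $Y=\Lambda_{1/4}(y)$, with $y>0$ to be chosen. Every operator $O$ equals $\Lambda_{1/2}(u)$, where $u(x)=\tau(O\bigotimes_i\kappa_{x_i}(2))$. For $O=W^\dagger(Z\otimes Y)W$, this reads
$$u(x)=\mathbb E_{x'}\,y(x')\operatorname{tr}\Big[Z\bigotimes_iS(x_i,x_i')\Big],$$
with the Hermitian single-site matrices
$$S_{e'e}(x,x')=\sqrt{D(e)D(e')}\;\tau\big(\sigma_e\,\kappa_{x'}(\tfrac14)\,\sigma_{e'}\,\kappa_x(2)\big).$$
The trace here has modulus at most $\sqrt{19/16}\,\sqrt{13}<4$. For $e=e'$ it equals $L(x+x'+e)$, where $L(0)=5/2$ and $L=1/2$ elsewhere. Also, $\mathbb E_{x,x'}S=D$.

For $x,z\in\mathcal G$, define
$$\bar L(z)=\frac{\sum_eD(e)^\beta L(z+e)}{\sum_eD(e)^\beta},\qquad\pi(z)=\frac{\bar L(z)}4,\qquad\Delta(x,z)=\frac{S(x,x+z)}{\bar L(z)}-D .$$
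Then $\pi$ is a probability distribution and $\bar L\ge1/2$. The definitions give $\operatorname{tr}(D^{\beta-1}\Delta)=0$ pointwise, and $\mathbb E\Delta=0$ when $x$ is uniform and $z\sim\pi$ is independent of $x$. We also have $|\Delta_{00}|\le12\delta^\beta$, and every other entry has modulus at most $9\sqrt\delta$. In this notation,
$$u(x)=\mathbb E_{z\sim\pi^{\otimes n}}\big[h(x,z)\,y(x+z)\big],\qquad h(x,z)=\operatorname{tr}\Big[Z\bigotimes_i(D+\Delta(x_i,z_i))\Big].\tag{15}$$

**Step 2: Writing $h$ as an average.** Let $\nu'$ be the law on $\mathcal G$ that gives $0$ with probability $1/24$ and a uniform element otherwise. Put $\nu=\pi*\nu'$. The three nontrivial Fourier coefficients of $\nu$ lie in $[1/96,1/48]$. There is therefore a unique $\Delta^\circ$ with
$$\Delta(x,z)=\mathbb E_{\xi\sim\nu}\Delta^\circ(x+\xi,z).$$
It is Hermitian, has mean zero, and satisfies the same trace condition. The entrywise bounds grow by a factor of at most $1+3\cdot96<300$. With $\delta=10^{-13}$, the hypotheses of Lemma 3 therefore hold for $\Delta^\circ$.

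Define $h^\circ$ from $\Delta^\circ$ as in (15), and put $k(x)=\mathbb E_z|h^\circ(x,z)|^{3/2}$. From here on, $z\sim\pi^{\otimes n}$ and $\xi\sim\nu^{\otimes n}$. Since $h(x,z)=\mathbb E_\xi h^\circ(x+\xi,z)$, Jensen's inequality and Lemma 3 give
$$\mathbb E_z|h(x,z)|^{3/2}\le\mathbb E_\xi k(x+\xi),\qquad\mathbb E\,k^{4/3}\le\mathbb E|h^\circ|^2\le\|D\|_\beta^{2n}.\tag{16}$$

**Step 3: The choice of $y$.** For $\eta>0$, put
$$g=k^{4/3}+\eta,\qquad G(x)=\mathbb E_{z'\sim\nu'^{\otimes n}}\,g(x+z'),\qquad y=G^{-1/2}.$$
Couple $\xi=z+z'$, so that $G(x+z)=\mathbb E[g(x+\xi)\mid z]$. At one site, the transition probabilities from $z$ to $\xi$ are at least $23/96$, while $\nu\le17/64$. They are therefore at least $\frac9{10}\nu(\xi)$. Hence the single-site conditional expectation factors as $AT$, where $T=\frac1{10}I+\frac9{10}\mathbb E_\nu$ and $A$ is a Markov kernel with $\pi A=\nu$.

Apply Jensen's inequality to $A^{\otimes n}$, and Lemma 2 with $r=3/4$ and $s=-3/2$. For every $x$, we obtain
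$$\big(\mathbb E_z\,G(x+z)^{-3/2}\big)^{-2/3}\ge\big(\mathbb E_\xi\,g(x+\xi)^{3/4}\big)^{4/3}\ge\big(\mathbb E_\xi\,k(x+\xi)\big)^{4/3}.$$
Together with (15), (16) and Hölder's inequality, this gives
$$|u(x)|\le\big(\mathbb E_z|h(x,z)|^{3/2}\big)^{2/3}\big(\mathbb E_z\,y(x+z)^3\big)^{1/3}\le1 .$$
Thus $0\le W^\dagger(Z\otimes Y)W=\Lambda_{1/2}(u)\le I$.

Finally, $\beta'\le2$, so (13) and (16) give
$$\tau(Y^{-\beta'})^{1/\beta'}\le(\mathbb E\,y^{-2})^{1/2}\le\big(\|D\|_\beta^{2n}+\eta\big)^{1/2}.$$
Substituting in (12) and letting $\eta\downarrow0$ proves (4). $\square$

## Appendix C: Proof of Proposition 4

Let $T_s$ multiply both $\chi_a$ and $\sigma_a$ by $s^{|a|}$, and put $\Lambda=\Lambda_{1/\sqrt3}$. Then $\Lambda T_s=T_s\Lambda=\Lambda_{s/\sqrt3}$. The $n$-fold depolarizing channel is $T_r$ with $r=1-4q/3$.

We need an operator form of reverse hypercontractivity. Its proof adapts the semigroup interpolation used for Harnack inequalities [14].

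**Lemma 4.** *Let $0<r<1$, $0<s_0\le5r/8$ and $37\ln(1/r)\le\ln2$. Then every $\varphi>0$ on $\mathcal G^n$ satisfies*
$$T_r\Big[(\Lambda T_{s_0/r}\varphi^2)^{-1/2}\Big]\le(\Lambda T_{s_0}\varphi)^{-1}.\tag{17}$$

**Proof:** For a function $k$, let $k^{ia}$ be its translate by $a\ne0$ in coordinate $i$. We first show that, for $\xi>0$, $s\le5/8$ and $k=T_s\xi$,
$$\frac14\sum_{i,a}\frac{(k^{ia}-k)^2}{k^{ia}}\le37\,\big[T_s(\xi\ln\xi)-k\ln k\big].\tag{18}$$

Fix $x$. Let $P=\bigotimes_iP_i$ be the law of its noisy copy under $T_s$, and put $\nu=\xi P/k(x)$. With divergences in nats, the bracket equals $k\,\mathrm{KL}(\nu\|P)$, which is at least $k\sum_i\mathrm{KL}(\nu_i\|P_i)$.

Let $\ell_a$ be the likelihood ratio of the translate of $P_i$ by $a$ relative to $P_i$, and put $\varrho=(1+3s)/(1-s)\le23/3$. Then
$$\ell_a\ge1/\varrho,\qquad\sum_{a\ne0}\ell_a\le\varrho+2,\qquad\mathbb E_{P_i}\ell_a=1,\qquad\mathbb E_{\nu_i}\ell_a=k^{ia}/k .$$
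The triangle inequality in $\ell^2$ gives
$$\frac{(k^{ia}-k)^2}{k^{ia}}\le k(1+\sqrt\varrho)^2\Big(\sqrt{\mathbb E_{\nu_i}\ell_a}-1\Big)^2\le k(1+\sqrt\varrho)^2\sum_{b\in\mathcal G}\ell_a(b)\Big(\sqrt{\nu_i(b)}-\sqrt{P_i(b)}\Big)^2 .$$
Sum over $a$ and $i$, and use $\sum_b(\sqrt{\nu_i}-\sqrt{P_i})^2\le\mathrm{KL}(\nu_i\|P_i)$. Since $(1+\sqrt\varrho)^2(\varrho+2)/4<37$, this proves (18).

Now put $u_1=\ln(1/r)$ and $c=(\ln2)/u_1\ge37$. For $0\le u\le u_1$, define
$$s=s_0e^u,\quad\gamma=e^{cu},\quad\xi=\varphi^\gamma,\quad k=T_s\xi,\quad g=\Lambda k,\quad\Psi(u)=T_{e^{-u}}\big(g^{-1/\gamma}\big).$$
The claim (17) is $\Psi(u_1)\le\Psi(0)$.

Since $\gamma\ge1$, we have $x^{-1/\gamma}=\int(x+t)^{-1}m_\gamma(dt)$ for a positive measure $m_\gamma$ on $[0,\infty)$. With $R_t=(g+t)^{-1}$, the map
$$\mathcal D(X)=\int R_tXR_t\,m_\gamma(dt)$$
is positive, and it is minus the derivative of $g\mapsto g^{-1/\gamma}$. In particular, $\mathcal D(g\ln g)=\gamma^{-1}g^{-1/\gamma}\ln g$.

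The semigroup $T_{e^{-u}}$ has generator $\mathcal Lg=\frac14\sum_{i,a}(g^{ia}-g)$. Here $g^{ia}$ is the conjugate of $g$ by $\sigma_a$ at site $i$, and $g^{ia}=\Lambda k^{ia}$. Differentiating gives
$$\Psi'=T_{e^{-u}}\Big[\mathcal L(g^{-1/\gamma})+\mathcal D(\mathcal Lg)-c\,\mathcal D\big(\Lambda T_s(\xi\ln\xi)-g\ln g\big)\Big].\tag{19}$$

With $d=g^{ia}-g$, the resolvent identity yields
$$(g^{ia}+t)^{-1}-R_t+R_t\,d\,R_t=R_t\,d\,(g^{ia}+t)^{-1}d\,R_t\le R_t\,d\,(g^{ia})^{-1}d\,R_t .$$
Complete positivity of $\Lambda$ and a Schur complement give
$$d\,(g^{ia})^{-1}d\le\Lambda\big((k^{ia}-k)^2/k^{ia}\big).$$
Operator convexity of $x\ln x$ gives $g\ln g\le\Lambda(k\ln k)$. The bracket in (19) is therefore at most
$$\mathcal D\Lambda\Big(\frac14\sum_{i,a}\frac{(k^{ia}-k)^2}{k^{ia}}-c\big[T_s(\xi\ln\xi)-k\ln k\big]\Big),$$
which is nonpositive by (18). Hence $\Psi'\le0$. $\square$

To prove (10), apply Lemma 1 with $\beta'=4$ and $w(e)=p(e)1\{|e|=j\}$. The resulting $Z$ is supported on errors of weight $j$. We may therefore replace $W$ in (12) by the full dilation $W=\sum_e\sqrt{p(e)}\,|e\rangle\otimes\sigma_e$. Put $f=\lambda_j^{-1/4}Z$, so that
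$$\sum_{e,e'}\sqrt{p(e)p(e')}\,|(f^2)_{ee'}|^2=\operatorname{tr}Z^4=1 .$$

Write $A=W^\dagger(f^2\otimes I)W=\sum_aA_a\sigma_a$, and let $b=2\sqrt{q(1-q)/3}+2q/3$. We have $\sum_e\sqrt{p(e)p(e+a)}=b^{|a|}$. Cauchy–Schwarz therefore gives
$$A_a^2\le b^{|a|}\sum_e\sqrt{p(e)p(e+a)}\,|(f^2)_{e,e+a}|^2 .$$
Thus $h=\sum_aA_ab^{-|a|/2}\chi_a$ satisfies $\mathbb E h^2\le1$ and $A=\Lambda T_{s_0}h$, where $s_0=\sqrt{3b}$.

For $q\le1/100$ we have $b<0.1216$, $s_0/r<0.613$ and $\ln(1/r)<0.0135$. Lemma 4 therefore applies. For $\eta>0$, put
$$\varphi=|h|+\eta,\qquad\tilde A=\Lambda T_{s_0}\varphi\ge A,\qquad Y=(\Lambda T_{s_0/r}\varphi^2)^{-1/4}.$$
Then $\tau(Y^{-4})=\mathbb E\varphi^2\le(1+\eta)^2$. By (17), $W^\dagger(I\otimes Y^2)W=T_r(Y^2)\le\tilde A^{-1}$.

Let $O=W^\dagger(f\otimes Y)W$. The Gram matrix of $(f\otimes I)W$ and $(I\otimes Y)W$ is positive semidefinite, so
$$\begin{pmatrix}\tilde A&O\\O&\tilde A^{-1}\end{pmatrix}\ge0 .$$
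It follows that $\|\tilde A^{-1/2}O\tilde A^{1/2}\|\le1$. The Hermitian operator $O$ is similar to this contraction, so $\|O\|\le1$. Hence $\|W^\dagger(Z\otimes Y)W\|\le\lambda_j^{1/4}$. Substituting in (12) and letting $\eta\downarrow0$ proves (10). $\square$
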